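# Minimax detection in spherical deconvolution: the second moment method is always sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, how many observations are needed to test the isotropy of directions seen through random rotations. The noise law and the set of alternatives are arbitrary, provided the density of the observations is bounded. The answer is given by the classical second moment lower bound. We prove that this bound is always attained up to a factor in the sample size, and we compute the best possible factor. In Gaussian white noise the factor is 2, for every subset of a Hilbert space. For densities bounded above and below, the same technique shows that sampling and white noise require the same order of observations for every pair of composite hypotheses and every bounded real functional. Up to logarithmic factors, this extends to estimation under any metric loss. No smoothness or convexity is assumed.

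## 1. Introduction

Deconvolution on the sphere goes back to van Rooij and Ruymgaart [25]. Healy, Hendriks and Kim [10] inverted the convolution with spherical harmonics, and Kim and Koo [15] found the minimax $\mathbb L_2$ rate. Kerkyacharian, Pham Ngoc and Picard [14] then used needlets to treat Besov classes and all $\mathbb L_p$ losses. Their motivation comes from ultra high energy cosmic rays, whose arrival directions may be uniform, may follow a smooth density, or may point to finitely many sources. What one wants to learn from such data is which scenario holds.

Tests of isotropy were later built by Faÿ et al. [8] for direct observations, and by Lacour and Pham Ngoc [18] and Kim, Koo and Pham Ngoc [16] for noisy ones. The optimality results concern smooth alternatives and noises whose Fourier matrices are invertible and decay regularly. Invertibility remains the standing assumption of the subject; see Jeon and Van Keilegom [13].

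These restrictions reflect a gap in minimax theory itself. For estimation in Hellinger distance, Le Cam [19] and Birgé [4] express the rate of a general class through its entropy. For linear functionals on convex classes, the two-point bound is always attained (Donoho and Liu [6], Polyanskiy and Wu [24]). To our knowledge there is no corresponding result for goodness of fit, even in white noise, and one proceeds class by class. The lower bound comes from the second moment of a mixture of likelihood ratios, and the upper bound from a test designed for the occasion. The two have been matched for ellipsoids, Besov bodies and diagonal inverse problems (Ermakov [7], Ingster and Suslina [12], Ingster, Sapatinas and Suslina [11]). For general combinatorial classes, the bounds of Addario-Berry et al. [1] need not match. The difficulty is that a second moment may be large because of a rare event, so its divergence does not by itself provide a test.

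We show that it does provide one when it diverges for every prior. Let $\mathcal G$ be any set of densities bounded by $A$, and put

$$\mathcal E_n=\inf_\mu\iint e^{n\langle g-1,g'-1\rangle}\,\mu(dg)\mu(dg'),$$

where $\mu$ ranges over the priors on $\mathcal G$. With a Poisson number of observations of mean $n$, the minimax risk $R_n$ for testing uniformity against $\mathcal G$ satisfies

$$\frac1{1+\mathcal E_n}\le R_n\le \mathcal E_{n/(1+\sqrt A)^2}^{-1/2}.$$

Thus the scalar products between the alternatives determine the difficulty of the problem. We also obtain a version for a prescribed prior, and one for polynomial statistics.

Our second aim is to compare sampling with white noise. Their asymptotic equivalence (Nussbaum [21]) needs smoothness and fails without it (Brown and Zhang [5]). We prove that minimax rates nevertheless pass from one model to the other for arbitrary classes.

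All the results follow from one negative moment inequality for a statistic that couples two replicas of the prior. Minimizing the second moment over priors is Ingster's idea, developed for product priors in [12]. Interpolation with coupled replicas is used for spin glasses by Guerra and Toninelli [9], and our supermartingale argument is in the spirit of Neveu's proof of hypercontractivity [20]. For hitting probabilities of Markov chains, an analogous sharpness of the second moment method is due to Benjamini, Pemantle and Peres [3].

The model is the following. We observe independent copies of

$$Z=\varepsilon X,$$

where $X\in\mathbb S^2$ has law $f$ and $\varepsilon\in SO(3)$ is independent of $X$. We write $Kf$ for the law of $Z$. If $f$ is the uniform probability $\sigma$, so is $Kf$. An alternative is a set $\mathcal F$ of laws, and we put $\mathcal G=K\mathcal F$. We assume that, for some $A>1$, its elements have densities with respect to $\sigma$ satisfying

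$$0\le g\le A\qquad\text{for all } g\in\mathcal G.\tag{1}$$

## 2. Some preliminaries about the observation models

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the scalar product and norm of the real space $\mathbb L_2(\sigma)$. The operator $K$ preserves the space $\mathbb H_l$ of spherical harmonics of degree $l$. Its restriction $K_l$ is given by the $l$th Fourier matrix of the noise. If $f_l$ is the component of $f$ in $\mathbb H_l$, then

$$\langle Kf-1,Kf'-1\rangle=\sum_{l\ge1}\langle K_lf_l,K_lf_l'\rangle.\tag{2}$$

The geometry enters only through this formula. Theorems 1–4 hold with any probability space in place of $(\mathbb S^2,\sigma)$, except that the example of optimality in Theorem 1 uses a space without atoms.

We consider two experiments of size $n>0$ with parameter $g$.

- **Model (P).** We observe the point process $\{Z_1,\dots,Z_N\}$, where $N$ is Poisson with mean $n$ and the $Z_i$ are independent with density $g$.
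- **Model (G).** We observe $Y(h)=\langle g,h\rangle+n^{-1/2}W(h)$ for $h\in\mathbb L_2$, where $W$ is a standard white noise. Here $g$ may be any element of $\mathbb L_2$ with integral 1, and (1) is not required.

In (P), every bounded function $\phi$ satisfies

$$\mathbb E_g\prod_i(1+\phi(Z_i))=e^{n\langle g,\phi\rangle}.\tag{3}$$

A sample of fixed size $N_0$ can imitate (P) unless $N>N_0$, and conversely unless $N<N_0$. Our results therefore hold for fixed sample sizes, with $n=(1\pm\eta)N_0$ and an additional error probability $O(e^{-c\eta^2N_0})$.

In either model, the minimax risk of testing $\mathcal G_0$ against $\mathcal G_1$ is

$$R_n(\mathcal G_0,\mathcal G_1)=\inf_{0\le\varphi\le1}\Big\{\sup_{g\in\mathcal G_0}\mathbb E_g\varphi+\sup_{g\in\mathcal G_1}\mathbb E_g(1-\varphi)\Big\}.$$

A superscript P or G indicates the model when necessary. We abbreviate $R_n(\{1\},\mathcal G)$ to $R_n(\mathcal G)$, and write $\mathbb P_0,\mathbb E_0$ under isotropy.

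**Lemma 1.** *The infimum defining $R_n(\mathcal G_0,\mathcal G_1)$ is attained. It equals the supremum of the risks over finite subsets of $\mathcal G_0$ and $\mathcal G_1$.*

Indeed, all the laws are dominated by $\mathbb P_0$, and the tests form a weak\* compact subset of $\mathbb L_\infty(\mathbb P_0)$. Each constraint $\mathbb E_{g_0}\varphi+\mathbb E_{g_1}(1-\varphi)\le r$ is closed, so the finite intersection property applies.

We shall often use Schur's theorem: entrywise products and entrywise exponentials of positive semidefinite matrices are positive semidefinite. It implies that

$$0\preceq\Gamma\preceq\Gamma'\quad\Longrightarrow\quad(e^{\Gamma_{jk}})\preceq(e^{\Gamma'_{jk}}),\tag{4}$$

because the difference has entries $e^{\Gamma_{jk}}(e^{\Gamma'_{jk}-\Gamma_{jk}}-1)$.

### 2.1. The second moment method

Define the *energy* of $\mathcal G$ by

$$\mathcal E_n(\mathcal G)=\inf_\mu\iint e^{n\langle g-1,g'-1\rangle}\mu(dg)\mu(dg'),\tag{5}$$

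where $\mu$ ranges over the finitely supported probabilities on $\mathcal G$. For bounded $\mathcal G$, allowing all Borel probabilities changes nothing, since $\mu$ can be replaced by the empirical measure of a large sample from it.

By Schur's theorem, the integral in (5) is convex in $\mu$, and the moments

$$s_p(\mu)=\iint\langle g-1,g'-1\rangle^p\mu(dg)\mu(dg'),\qquad p=1,2,\dots,$$

are nonnegative. Hence $\mathcal E_n\ge1$, and $\mathcal E_n$ is nondecreasing in $n$. The following bound is classical; see [12].

**Proposition 1.** *In both models,*

$$R_n(\mathcal G)\ge\max\Big\{\frac1{1+\mathcal E_n(\mathcal G)},\ 1-\frac12\sqrt{\mathcal E_n(\mathcal G)-1}\Big\}.$$

To see this, let $L$ be the likelihood ratio of the mixture under $\mu$. By (3), or its Gaussian analogue, $\mathbb E_0L^2$ is the integral in (5). The risk is at least $\mathbb E_0\min(1,L)=1-\frac12\mathbb E_0|L-1|$. The Cauchy–Schwarz inequality gives the second bound, and also

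$$\mathbb E_0\min(1,L)\ge\mathbb E_0\frac L{1+L}\ge\frac1{\mathbb E_0[L(1+L)]}.$$

## 3. Construction of the replica statistic

### 3.1. The equilibrium prior

Let $\mathcal G=\{g_1,\dots,g_m\}$, $u_j=g_j-1$ and $t>0$. Let $\mu$ attain $\mathcal E_t(\mathcal G)$. Moving a little mass toward $g_j$ cannot decrease the energy, so

$$\sum_k\mu_ke^{t\langle u_j,u_k\rangle}\ge\mathcal E_t(\mathcal G)\qquad\text{for every } j.\tag{6}$$

The left side is the mean, under $g_j$, of the mixture likelihood ratio at size $t$. We need to turn this large mean into a statistic that is large with high probability.

### 3.2. Coupling two replicas

Fix $0<\beta<1$ and put $\alpha=(1-\beta)/\beta$. Call a pair $(B,D)$ *admissible* if $B>0$, $D>1$ and

$$A\big\{(1+2x+Dx^2)^{-\alpha}-1+2\alpha x\big\}\le\alpha Bx^2\qquad\text{for all } x\in\mathbb R.\tag{7}$$

Take real numbers $c_1,\dots,c_m$ of any signs and functions $h_1,\dots,h_m\in\mathbb L_2$, bounded in model (P). They define the exponential sum

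$$\Phi(g)=\sum_jc_je^{\langle g,h_j\rangle}.$$

In model (P), put $v_j=h_j/n$ and define the *replica statistic*

$$H=\sum_{j,k}c_jc_k\,e^{nB\langle v_j,v_k\rangle}\prod_i\big(1+v_j+v_k+Dv_jv_k\big)(Z_i).\tag{8}$$

In model (G), define

$$H=\sum_{j,k}c_jc_k\exp\Big\{Y(h_j+h_k)-\frac{\|h_j+h_k\|^2}{2n}+\frac{2\langle h_j,h_k\rangle}{\beta n}\Big\}.\tag{9}$$

We shall prove that $H\ge0$ and that, under every $g$, $H$ is rarely much smaller than $\Phi(g)^2$. No control of its variance is needed.

## 4. Testing algorithm: Thresholding the replica statistic

Set

$$\kappa_\beta=\frac{(1-\beta)(A-1)^2}{\beta A+1-\beta-A^\beta}\ \text{ in (P)},\qquad\kappa_\beta=\frac2\beta\ \text{ in (G)}.$$

Thus $\kappa_{1/2}$ equals $(1+\sqrt A)^2$ in (P) and $4$ in (G). As $\beta\to1$, $\kappa_\beta$ tends to

$$\kappa_1=\frac{(A-1)^2}{A\log A-A+1}\ \text{ in (P)},\qquad\kappa_1=2\ \text{ in (G)}.$$

In model (P) we use the parameters

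$$x_0=\frac{A-1}{\kappa_\beta},\qquad D=\frac{A^\beta-1-2x_0}{x_0^2},\qquad B=\kappa_\beta-D.\tag{10}$$

For a finite alternative, let $t=n/\kappa_\beta$ and let $\mu$ be the equilibrium prior. Compute $H$ with $c_j=\mu_j$ and $h_j=tu_j$, and reject isotropy with probability

$$\varphi=\min\big\{1,\ (1-\beta)H/\mathcal E_t^{\,2-\beta}\big\}.\tag{11}$$

Rejecting when $H>\mathcal E_t^{\,2-\beta}$ avoids randomization and at most doubles the bound below.

### 4.1. Performances of the procedure

The first theorem is the converse of Proposition 1.

**Theorem 1.** *Let $\mathcal G$ be any nonempty alternative, satisfying (1) in model (P).*

*(a) For all $n>0$ and $0<\beta<1$,*

$$R_n(\mathcal G)\le\mathcal E_{n/\kappa_\beta}(\mathcal G)^{-(1-\beta)}.$$

*For finite $\mathcal G$, the test (11) satisfies this bound.*

*(b) Along any sequence of problems with the same $A$, $\mathcal E_n\to\infty$ implies $R_{\kappa n}\to0$ for every $\kappa>\kappa_1$. For every $\kappa<\kappa_1$, there is a sequence with $\mathcal E_n\to\infty$ and $R_{\kappa n}\to1$.*

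**Corollary 1.** *Let $n^*=\inf\{n:R_n(\mathcal G)\le1/4\}$ and*

$$\rho=\inf_\mu\sup_{p\ge1}\frac{s_p(\mu)^{1/p}}p.$$

*Then $1/(2e\rho)\le n^*\le16\kappa_{1/2}/\rho$.*

The next theorem deals with a prescribed prior and with statistics of prescribed degree.

**Theorem 2.** *In the setting of Theorem 1, let $\mathcal G$ be finite and $t=n/\kappa_\beta$.*

*(a) For every prior $\mu$ with support $\mathcal G$ and every $\Lambda\ge1$, there is a set $S\subset\mathcal G$ such that*

$$\iint_{S\times S}e^{t\langle g-1,g'-1\rangle}\mu(dg)\mu(dg')\le\Lambda,\qquad R_n(\mathcal G\setminus S)\le\Lambda^{-(1-\beta)},$$

*with the convention $R_n(\emptyset)=0$.*

*(b) Define $\mathcal E_t^{(p)}$ as in (5), replacing the exponential by its Taylor polynomial of degree $p$. There is a test of risk at most $(\mathcal E_t^{(p)})^{-(1-\beta)}$ that is a nondecreasing function of one statistic. This statistic is a polynomial in $Y$ of degree at most $2p$ in (G), and a sum of $U$-statistics of orders at most $2p$ in (P).*

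The last two theorems compare the models. In each of the following situations we speak of a *first* and a *second* experiment.

- **(i)** All densities are at most $A$. The first experiment is (G), the second is (P), and $c_0=4A$.
- **(ii)** All densities are bounded and at least $a>0$. The first experiment is (P), the second is (G), and $c_0=4/a$.

**Theorem 3.** *Let $\mathcal G_0,\mathcal G_1$ be any sets of densities satisfying (i) or (ii). If their testing risk in the first experiment of size $n$ is $R\le1/2$, then their risk in the second experiment of size $c_0n$ is at most $\sqrt R$.*

Let now $\Psi$ be any map from $\mathcal F$ to a metric space $(E,d)$. Say that *accuracy $r$ is attainable* if some estimator satisfies $\mathbb P_{Kf}\{d(\hat\Psi,\Psi(f))\le r\}\ge3/4$ for all $f\in\mathcal F$.

**Theorem 4.** *There is an absolute constant $C$ with the following property. Suppose that $K\mathcal F$ satisfies (i) or (ii), and that accuracy $r>0$ is attainable in the first experiment of size $n$.*

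*(a) If $\Psi$ is real and bounded, accuracy $3r$ is attainable in the second experiment of size $Cc_0n$.*

*(b) If $\Psi(\mathcal F)$ is covered by at most $\exp(2^k)$ balls of radius $r$, for an integer $k\ge1$, accuracy $(2k+3)r$ is attainable in the second experiment of size $Ckc_0n$.*

The proofs are in Section 6.

**Remarks.**

1. In (G), the set $\mathcal G-1$ is an arbitrary subset of a separable Hilbert space. Theorem 1 says that the optimized second moment bound never misses a detection threshold by more than a factor $\sqrt2$ in signal strength. This gap has been met in particular models by Banks et al. [2] and Perry, Wein and Bandeira [22]. There may also be no gap at all, as for a spherical spike in a Wigner matrix [23].

2. Theorem 2(a) shows that conditioning the prior on a good event is always enough, up to the factor $\kappa_\beta$. Suppose that the Bayes risk under $\mu$ at size $n$ is at least $\delta$, and choose $\Lambda^{-(1-\beta)}=\delta/2$. Then $\mu(S)\ge\delta/2$, and the second moment of $\mu(\cdot\mid S)$ at size $n/\kappa_\beta$ is at most $4\Lambda/\delta^2$.

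3. The quantity $\mathcal E^{(p)}_t$ is the smallest squared norm of the low-degree likelihood ratio, whose boundedness is used as evidence of computational hardness [17]. Theorem 2(b) gives an implication in the other direction: its divergence yields a consistent polynomial test.

4. Since $\mathcal G$ is arbitrary, adaptation is included. If the smoothness or the noise law is unknown, take the union of the corresponding sets. Its energy determines the price of not knowing them.

5. For the Besov balls and $\mathbb L_p$ losses of [14], with $r$ a power of $n$, one has $k=O(\log n)$ in Theorem 4(b). The same holds for every class of polynomial entropy, so polynomial minimax rates have the same exponent in the two models when the densities are bounded above and below. We do not know whether the factor $k$ can be removed.

6. Computing the energy is a convex quadratic problem, but it may be a large one. We make no claim of polynomial running time for a general alternative.

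### 4.2. Condition (1) and the law of the noise

Condition (1) holds for every noise law if $X$ has a density bounded by $A$. It also holds for every law of $X$, including point masses, if $\varepsilon$ has a density bounded by $A$ with respect to the Haar probability. The lower bound in (ii) holds whenever $f\ge a\sigma$, that is, in the presence of an isotropic background.

No invertibility is required, which matters for simple noises. A rotation about a fixed axis through an angle uniform on $[0,\pi/8]$, as in the simulations of [14], has $K_l$ singular for $l\ge16$. The Rosenthal law has $K_l=b_l\,\mathrm{Id}$ with

$$b_l=\Big(\frac{\sin((l+1/2)\theta)}{(2l+1)\sin(\theta/2)}\Big)^q.$$

When $\theta/\pi$ is irrational, $|b_l|$ is not comparable to any power of $l$.

Two noises can be compared through their Fourier matrices. The following is immediate from (2) and (4).

**Proposition 2.** *If $\|K_lh\|\le c\|K_l'h\|$ for all $l\ge1$ and $h\in\mathbb H_l$, then $\mathcal E_n(K\mathcal F)\le\mathcal E_{c^2n}(K'\mathcal F)$ for every $\mathcal F$.*

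In particular, under (1), all noises that are ordinary smooth of order $\nu$ in the sense of [14, 15] have critical sample sizes of the same order, whatever the alternative.

## 5. Examples

**Example 1** (a pattern of unknown orientation). Suppose that the noise law is invariant under conjugation, so that $K_l=b_l\,\mathrm{Id}$. Let $\mathcal F$ consist of the rotated copies of one law $f$. By convexity and invariance, the Haar measure is an equilibrium prior. Hence

$$\mathcal E_n=\int_{SO(3)}\exp\Big\{n\sum_{l\ge1}b_l^2\langle f_l,f_l\circ U\rangle\Big\}\,dU.$$

For a point source of relative flux $w$, that is, $f=(1-w)\sigma+w\delta_x$, this becomes

$$\mathcal E_n=\frac12\int_{-1}^1\exp\Big\{nw^2\sum_{l\ge1}(2l+1)b_l^2P_l(z)\Big\}\,dz,$$

where the $P_l$ are the Legendre polynomials. Condition (1) holds if $\sum(2l+1)|b_l|<\infty$. This covers the Rosenthal law with $q\ge3$ and any angle.

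The same argument applies whenever a compact group of isometries acts transitively on $\mathcal G-1$. For instance, in the problem of [1], a subset $S$ from a given class has its Gaussian coordinates shifted. For every transitive class, the critical shift is determined up to an absolute constant by the Laplace transform of $|S\cap S'|$, with $S,S'$ independent and uniform.

**Example 2** (Sobolev alternatives and arbitrary noise). Choose an orthonormal basis $(e_i)$ of $\bigoplus_{l\ge1}\mathbb H_l$ with $e_i\in\mathbb H_{l_i}$ and $K^*Ke_i=b_i^2e_i$. Let $\mathcal F$ consist of the functions $1+\sum\theta_ie_i$ such that

$$\sum l_i^{2s}\theta_i^2\le M^2,\qquad\sum\theta_i^2\ge\delta^2.$$

Take $s>1$ and $M$ small enough that these functions lie between 0 and 2. Put $V=\inf_{\mathcal F}\sum b_i^4\theta_i^4$. Then

$$1+n^2V/2\le\mathcal E_n\le\exp(n^2V/2).$$

The upper bound follows by giving the $\theta_i$ independent signs. For the lower bound, $s_2(\mu)\ge\sum b_i^4(\int\theta_i^2d\mu)^2\ge V$, because the sequence $(\int\theta_i^2d\mu)^{1/2}$ satisfies both constraints. Thus $n^*\asymp V^{-1/2}$ with absolute constants. The extremal problem familiar from white noise [7, 11] governs spherical deconvolution for every noise law.

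## 6. Proof of Theorems 1–4

Everything rests on the following proposition. With the notation of Section 3.2, define for a bounded function $\omega\ge0$

$$Q_g(\omega)=\sum_{j,k}c_jc_k\exp\big\{\langle g,h_j+h_k\rangle+\langle\omega,h_jh_k\rangle\big\}.$$

By (4), $Q_g(\omega)$ is nondecreasing in $\omega$.

**Proposition 3.** *In model (P), assume that $g\le A$ and that $(B,D)$ is admissible. In both models $H\ge0$, and*

$$\mathbb E_gH=Q_g\Big(\frac{B+Dg}n\Big)\ \text{ in (P)},\qquad\mathbb E_gH=Q_g\Big(\frac2{\beta n}\Big)\ \text{ in (G)}.\tag{12}$$

*Moreover, if $\Phi(g)\ne0$,*

$$\mathbb E_gH^{-\alpha}\le|\Phi(g)|^{-2\alpha}.\tag{13}$$

*Proof.* The identities (12) follow from (3) and from the Gaussian Laplace transform.

*Model (P).* Give the observations arrival times $t_i$, so that $(t_i,Z_i)$ is a Poisson process on $[0,n]\times\mathbb S^2$ with intensity $dt\,g\,d\sigma$. Consider the matrices

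$$G_t(j,k)=c_jc_k\,e^{tB\langle v_j,v_k\rangle+(n-t)\langle g,v_j+v_k\rangle}\prod_{t_i\le t}(1+v_j+v_k+Dv_jv_k)(Z_i).$$

We have

$$1+v_j+v_k+Dv_jv_k=(1+v_j)(1+v_k)+(D-1)v_jv_k,$$

so $G_t$ is positive semidefinite by Schur's theorem. Let $M_t$ be the sum of its entries. Then $M_t\ge0$, $M_0=\Phi(g)^2$ and $M_n=H$.

Suppose that $M_0>0$. As long as $M_t>0$, put

$$x_t(z)=\frac1{M_t}\sum_{j,k}G_t(j,k)v_k(z),\qquad q_t(z)=\frac1{M_t}\sum_{j,k}G_t(j,k)v_j(z)v_k(z).$$

The Cauchy–Schwarz inequality for the form $G_t$ gives the essential fact

$$q_t(z)\ge x_t(z)^2.\tag{14}$$

Between arrivals,

$$\frac d{dt}\log M_t=\int(Bq_t-2gx_t)\,d\sigma\ge-A^2/B.$$

An arrival at $z$ multiplies $M$ by $1+2x_{t-}(z)+Dq_{t-}(z)$, which is at least $1-1/D$. Therefore

$$M_t\ge M_0e^{-nA^2/B}(1-1/D)^N>0$$

on all of $[0,n]$. It follows that $M_t^{-1}$, $|x_t|$ and $q_t$ are bounded by $C_1^{N+1}$ for a deterministic $C_1$. All terms below are thus integrable, and the compensation formula for Poisson processes gives

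$$\mathbb E_gM_n^{-\alpha}-M_0^{-\alpha}=\mathbb E_g\int_0^nM_t^{-\alpha}\int\Big[g\big\{(1+2x_t+Dq_t)^{-\alpha}-1+2\alpha x_t\big\}-\alpha Bq_t\Big]d\sigma\,dt.$$

The square bracket decreases in $q_t$, so by (14) it is at most its value at $q_t=x_t^2$. That value is affine in $g(z)\in[0,A]$. It is nonpositive at $0$, and nonpositive at $A$ by (7). This proves (13).

*Model (G).* Let $(W_t)$ be a standard Brownian motion in the span of the $h_j$, and represent the noise $n^{-1/2}W$ as $W_{1/n}$. Put $\kappa=2/\beta=2(1+\alpha)$ and

$$G_t(j,k)=c_jc_k\exp\Big\{\langle g+W_t,h_j+h_k\rangle-\frac t2\|h_j+h_k\|^2+t\kappa\langle h_j,h_k\rangle\Big\}.$$

This matrix has the form $a_ja_ke^{t(\kappa-1)\langle h_j,h_k\rangle}$, so it is positive semidefinite. The sum $M_t$ of its entries satisfies $M_0=\Phi(g)^2$, $M_{1/n}=H$ and

$$dM_t=2\langle X_t,dW_t\rangle+\kappa J_t\,dt,$$

where $X_t=\sum_{j,k} G_t(j,k)h_k$ and $J_t=\sum_{j,k} G_t(j,k)\langle h_j,h_k\rangle\ge0$. The Cauchy–Schwarz inequality gives $\|X_t\|^2\le M_tJ_t$.

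For $\eta>0$, Itô's formula shows that the drift of $(M_t+\eta)^{-\alpha}$ is

$$\alpha(M_t+\eta)^{-\alpha-2}\big\{2(1+\alpha)\|X_t\|^2-\kappa J_t(M_t+\eta)\big\}\le0.$$

This bounded process is therefore a supermartingale. Letting $\eta\downarrow0$ gives (13). ∎

**Lemma 2.** *The pair (10) is admissible. For $\beta=1/2$, the pair $(B,D)=(2A,2)$ is also admissible.*

*Proof.* The second assertion follows from

$$\frac1{1+2x+2x^2}-1+2x=\frac{2x^2(1+2x)}{1+2x+2x^2}\le2x^2.$$

For the first, let $\psi(y)=\beta\int_1^ys^{\beta-2}ds$. Direct integration gives

$$x_0=\int_0^1\psi(1+\tau(A-1))\,d\tau.$$

Differentiate in $A$. Chebyshev's integral inequality and then Jensen's inequality yield

$$\frac{dx_0}{dA}=\beta\int_0^1\tau(1+\tau(A-1))^{\beta-2}d\tau<\frac\beta2\Big(\int_0^1\frac{d\tau}{(1+\tau(A-1))^2}\Big)^{1-\beta/2}=\frac\beta2A^{\beta/2-1}.$$

Hence $1+x_0<A^{\beta/2}$, which means that $D>1$. Since $\psi$ is concave and $\psi(1)=0$, we also have $x_0\ge\psi(A)/2$. Thus

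$$Bx_0^2=(A+1)x_0-(A^\beta-1)\ge\beta\int_1^A\Big(\frac{A+1}2-s\Big)s^{\beta-2}ds>0.$$

Now put $P(x)=1+2x+Dx^2>0$ and $U(x)=A-2\alpha Ax+\alpha Bx^2$. Inequality (7) says that $UP^\alpha\ge A$. By (10), $P(x_0)=A^\beta$. The formula for $Bx_0^2$, together with

$$\alpha(A-1)x_0=A+\alpha-(1+\alpha)A^\beta,$$

gives $U(x_0)=A^\beta$ as well. So $UP^\alpha=A$ at both $0$ and $x_0$.

The derivative of $UP^\alpha$ has the sign of $U'P+\alpha UP'$, a cubic with positive leading coefficient. This cubic vanishes at $0$. At $x_0$ it equals $2\alpha A^\beta(\kappa_\beta x_0-A+1)=0$. By Rolle's theorem, its third root lies strictly between $0$ and $x_0$. Consequently $0$ and $x_0$ are the global minima of $UP^\alpha$. ∎

**Lemma 3.** *Let $H\ge0$ satisfy $\mathbb E_gH\le\lambda_0$ on $\mathcal G_0$ and $\mathbb E_gH^{-\alpha}\le\lambda_1^{-\alpha}$ on $\mathcal G_1$, where $\lambda_0,\lambda_1>0$. With $\tau=\lambda_0^\beta\lambda_1^{1-\beta}$, the test $\varphi=\min\{1,(1-\beta)H/\tau\}$ has risk at most $(\lambda_0/\lambda_1)^{1-\beta}$.*

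*Proof.* The weighted arithmetic–geometric mean inequality gives $(1-\beta)s+\beta s^{-\alpha}\ge1$ for $s>0$. Hence $1-\varphi\le\beta(H/\tau)^{-\alpha}$, and the risk is at most

$$(1-\beta)\lambda_0/\tau+\beta(\tau/\lambda_1)^\alpha=(\lambda_0/\lambda_1)^{1-\beta}.\qquad∎$$

### 6.1. Proof of Theorem 1 and Corollary 1

By Lemma 1 we may assume that $\mathcal G$ is finite, since passing to a subset does not decrease the energy. Take $t=n/\kappa_\beta$, $c_j=\mu_j$ and $h_j=tu_j$. Since $\int u_j\,d\sigma=0$, (12) gives

$$\mathbb E_0H=Q_1(1/t)=\mathcal E_t.$$

By (6), $\Phi(g)\ge\mathcal E_t$ on $\mathcal G$, so (13) gives $\mathbb E_gH^{-\alpha}\le\mathcal E_t^{-2\alpha}$. Lemma 3, with $\lambda_0=\mathcal E_t$ and $\lambda_1=\mathcal E_t^2$, proves (a). The first assertion of (b) follows by choosing $\beta$ with $\kappa_\beta<\kappa$.

*Optimality of $\kappa_1$ in (P).* Divide the sphere into $m$ cells $C_j$ of equal measure. Let

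$$g_j=b+(A-b)\mathbf 1_{C_j},\qquad b=\frac{m-A}{m-1},\qquad n=\lambda m\log m,$$

and let $m\to\infty$. The uniform prior is an equilibrium prior by symmetry, and

$$\langle u_j,u_k\rangle=(A-b)^2(\delta_{jk}/m-1/m^2).$$

Thus $\mathcal E_n\to\infty$ if $\lambda(A-1)^2>1$.

Let $N_j$ be the number of points in $C_j$, and let $A'=A/b$. The mixture likelihood ratio is

$$L=b^Ne^{n(1-b)/b}\cdot\frac1m\sum_j\xi_j,\qquad\xi_j=(A')^{N_j}e^{-n(A'-1)/m}.$$

Under $\mathbb P_0$, the first factor tends to 1 in probability, because $n(1-b)^2\to0$. The $\xi_j$ are independent with mean 1, and

$$\log\mathbb E_0\xi_j^{1+s}=\lambda\log m\,\big\{(A')^{1+s}-1-(1+s)(A'-1)\big\}.$$

If $\lambda(A\log A-A+1)<1$, then $\mathbb E_0\xi_j^{1+s}=o(m^s)$ for some fixed $s\in(0,1)$. The von Bahr–Esseen inequality [26] states that independent centered variables satisfy $\mathbb E|\sum\eta_j|^{1+s}\le2\sum\mathbb E|\eta_j|^{1+s}$. It follows that $L\to1$ in probability, and so $R_n\ge\mathbb E_0\min(1,L)\to1$. The ratio of the two critical values of $\lambda$ is $\kappa_1$.

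*Optimality in (G).* Take $m$ orthonormal functions $u_j$ of mean zero and $n=\lambda\log m$. Then $\mathcal E_n=1+(m^\lambda-1)/m$ tends to infinity for $\lambda>1$. The individual likelihood ratios $\xi_j$ are independent, with $\mathbb E_0\xi_j^{1+s}=m^{\lambda s(1+s)/2}$. The same argument gives $R_n\to1$ for $\lambda<2$.

*The corollary.* The integral in (5) equals $1+\sum_{p\ge1}n^ps_p(\mu)/p!$. If $n<1/(2e\rho)$, there is a prior for which the $p$th term is at most $2^{-p}$ for every $p$. Then $\mathcal E_n\le2$, and $R_n\ge1/2$ by Proposition 1. If $t=16/\rho$, then for every prior some term at size $t$ is at least 15. Hence $\mathcal E_t\ge16$, and (a) with $\beta=1/2$ gives $R_{\kappa_{1/2}t}\le1/4$. ∎

### 6.2. Proof of Theorem 2

(a) Let $c$ maximize

$$2\Lambda\sum_jc_j-\sum_{j,k}c_jc_ke^{t\langle u_j,u_k\rangle}\qquad\text{subject to } 0\le c_j\le\mu_j,$$

and take $h_j=tu_j$. The first-order conditions say that $\Phi(g_j)\ge\Lambda$ if $c_j<\mu_j$, and that $\Phi(g_j)\le\Lambda$ if $c_j>0$. Therefore

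$$\mathbb E_0H=\sum_{j,k}c_jc_ke^{t\langle u_j,u_k\rangle}=\sum_jc_j\Phi(g_j)\le\Lambda.$$

Let $S=\{g_j:c_j=\mu_j\}$. The first inequality of the theorem follows because all terms of the double sum are nonnegative. The second follows from (13) and Lemma 3, with $\lambda_0=\Lambda$ and $\lambda_1=\Lambda^2$.

(b) Write $\exp_p$ for the Taylor polynomial, and let $\mu$ attain $\mathcal E_t^{(p)}\ge1$. As in (6), $\sum_k\mu_k\exp_p(t\langle u_j,u_k\rangle)\ge\mathcal E_t^{(p)}$ for all $j$.

The functional $\ell(\phi)=\sum_{i\le p}\phi^{(i)}(0)/i!$ is the limit, as $\eta\to0$, of finite difference functionals $\sum_{i\le p}a_i^\eta\phi(i\eta)$. Apply Proposition 3 with coefficients $\mu_ja_i^\eta$ and functions $i\eta tu_j$. As $\eta\to0$,

$$\Phi_\eta(g_j)\to\sum_k\mu_k\exp_p(t\langle u_j,u_k\rangle),\qquad\mathbb E_0H_\eta\to\mathcal E_t^{(p)}.$$

The second limit holds because applying $\ell$ to $e^{ss'x}$ in both $s$ and $s'$ gives $\exp_p(x)$.

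The statistics $H_\eta$ converge pointwise to some $H\ge0$. This limit is obtained from (8) or (9) by replacing $(h_j,h_k)$ with $(stu_j,s'tu_k)$ and applying $\ell$ in $s$ and $s'$. At most $2p$ derivatives are taken, all at $s=s'=0$, so $H$ has the announced form. Fatou's lemma gives $\mathbb E_0H\le\mathcal E_t^{(p)}$ and $\mathbb E_{g_j}H^{-\alpha}\le(\mathcal E_t^{(p)})^{-2\alpha}$. Lemma 3 concludes. ∎

### 6.3. Proof of Theorem 3

**Lemma 4.** *Let $\mathcal G$ be a finite set satisfying (i) or (ii). Let $F$ be a statistic of the first experiment of size $n$ with values in $[0,1]$, and let $\eta>0$. There is a statistic $H\ge0$ of the second experiment of size $c_0n$ such that, for all $g\in\mathcal G$,*

$$\mathbb E_gH\le\mathbb E_gF+\eta,\qquad\mathbb E_gH^{-1}\le(\mathbb E_gF-\eta)_+^{-2}.$$

*Proof.* If $F$ is randomized, replace it by its conditional expectation given the data. In situations (i) and (ii) respectively, consider

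$$\tilde F=\sum_jc_je^{Y(h_j)-\|h_j\|^2/(2n)},\qquad\tilde F=\sum_jc_j\prod_i\Big(1+\frac{h_j(Z_i)}n\Big),$$

with bounded $h_j$. Such statistics are dense in $\mathbb L_2(\sum_{g\in\mathcal G}\mathbb P_g)$. In (i), this follows from the uniqueness of Laplace transforms. In (ii), it follows from the monotone class theorem, since the products with $-n\le h\le0$ form a multiplicative class of bounded functions generating the $\sigma$-field.

Since $F^2\le F$, we can thus choose $\tilde F$ with $\mathbb E_g\tilde F^2\le\mathbb E_gF+\eta$ and $\mathbb E_g\tilde F\ge\mathbb E_gF-\eta$ on $\mathcal G$. In both situations $\mathbb E_g\tilde F=\Phi(g)$. Build $H$ from the same $c_j$ and $h_j$, with $\beta=1/2$.

In (i), take $(B,D)=(2A,2)$. Then

$$\mathbb E_gH=Q_g\Big(\frac{2A+2g}{4An}\Big)\le Q_g(1/n)=\mathbb E_g\tilde F^2.$$

In (ii), by (12) and (3),

$$\mathbb E_gH=Q_g(a/n)\le Q_g(g/n)=\mathbb E_g\tilde F^2.$$

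The bound on $\mathbb E_gH^{-1}$ is (13). ∎

Now let $F$ be an optimal test in the first experiment, with maximal errors $e_0$ and $e_1$, so that $e_0+e_1=R$. Apply Lemmas 4 and 3 to finite subsets of the hypotheses, let $\eta\to0$, and use Lemma 1. The risk in the second experiment is at most $\sqrt{e_0}/(1-e_1)$. This is at most $\sqrt R$, because $R\le1/2$ gives $R(1-e_1)^2\ge R-e_1=e_0$. ∎

### 6.4. Proof of Theorem 4

Our estimators will take values in a fixed finite set. The compactness argument of Lemma 1 therefore lets us assume that $\mathcal F$ is finite. In both models, an experiment of size $jn$ can be split into $j$ independent experiments of size $n$.

Let $(F_y)_{y\in\mathcal L}$ be a finite family of indicators in the first experiment. Take the statistics $H_y$ of Lemma 4, with $\eta$ small, and set $\mathcal S=\{y:H_y\ge\delta\}$. By Markov's inequality,

$$\mathbb P(y\in\mathcal S)\le\frac{\mathbb EF_y+\eta}\delta,\qquad\mathbb P(y\notin\mathcal S)\le2\delta\ \text{ if }\ \mathbb EF_y\ge\frac34.\tag{15}$$

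(a) By taking the median of a bounded number of copies, we may assume that $|\hat\Psi-\Psi(f)|>r$ has probability at most $10^{-3}$. Let $\mathcal L$ be a finite part of $r\mathbb Z$ containing a point within $r$ of each value of $\Psi$. Put $F_y=\mathbf 1\{|\hat\Psi-y|\le2r\}$ and $\delta=1/16$.

By (15), $\mathcal S$ is nonempty with probability at least $7/8$. At most five of the $F_y$ are nonzero, and those with $|y-\Psi(f)|>3r$ vanish unless $\hat\Psi$ fails. So $\mathcal S$ contains such a point with probability at most $16(5\cdot10^{-3}+\eta|\mathcal L|)<1/8$. The smallest element of $\mathcal S$ is then a suitable estimator.

(b) We shorten a list of candidates in $k$ steps, each using a fresh sample of size $c_0n$. Put $\delta=1/(24k)$. Suppose that the current list $\mathcal L$ has at most $m$ elements, one of which, say $y_0$, is within distance $t$ of $\Psi(f)$. Define

$$F_y=\mathbf 1\big\{d(\hat\Psi,y)\le t+r\big\}\,\mathbf 1\big\{\#\{y'\in\mathcal L:d(\hat\Psi,y')\le t+r\}\le\sqrt m\big\},$$

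so that $\sum_yF_y\le\sqrt m$. Let $\mathcal S'$ retain each element of $\mathcal L$ independently with probability $\min\{1,1/(\delta\sqrt m)\}$. The new list is $\mathcal S\cup\mathcal S'$.

Its expected size is at most $3\sqrt m/\delta$. Its size therefore exceeds $3\sqrt m/\delta^2$ with probability at most $\delta$. It also contains a point within $t+2r$ of $\Psi(f)$ with probability at least $1-2\delta$, as we see in two cases.

- If more than $\sqrt m$ elements of $\mathcal L$ are within $t+2r$ of $\Psi(f)$, then $\mathcal S'$ misses all of them with probability at most $e^{-1/\delta}\le\delta$.
- Otherwise $F_{y_0}=1$ whenever $d(\hat\Psi,\Psi(f))\le r$, and (15) applies to $y_0$.

Start from the centers of the covering, with $m_0=\exp(2^k)$ and $t=r$. The recursion $m_{i+1}=3\delta^{-2}\sqrt{m_i}$ gives $m_k\le9e\delta^{-4}$. Outside an event of probability at most $3k\delta=1/8$, the last list has at most $m_k$ elements, one of which is within $t=(2k+1)r$ of $\Psi(f)$.

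Finally, for each $y$ in this list, consider the hypotheses $d(\Psi(f),y)\le t$ and $d(\Psi(f),y)>t+2r$. In the first experiment, comparing $d(\hat\Psi,y)$ with $t+r$ errs with probability at most $1/4$ under each. A majority vote over $O(\log(k+1))$ copies reduces the risk to $(8m_k)^{-2}$. By Theorem 3, a fresh second experiment of size $O(c_0n\log(k+1))$ gives tests of risk at most $1/(8m_k)$. They are all correct with probability at least $7/8$. In that case some $y$ is accepted, and every accepted $y$ is within $(2k+3)r$ of $\Psi(f)$. The total size is $O(kc_0n)$. ∎

## References

[1] Addario-Berry, L., Broutin, N., Devroye, L. and Lugosi, G. (2010). On combinatorial testing problems. *Ann. Statist.* **38** 3063–3092.

[2] Banks, J., Moore, C., Vershynin, R., Verzelen, N. and Xu, J. (2018). Information-theoretic bounds and phase transitions in clustering, sparse PCA, and submatrix localization. *IEEE Trans. Inform. Theory* **64** 4872–4894.

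[3] Benjamini, I., Pemantle, R. and Peres, Y. (1995). Martin capacity for Markov chains. *Ann. Probab.* **23** 1332–1346.

[4] Birgé, L. (1983). Approximation dans les espaces métriques et théorie de l'estimation. *Z. Wahrsch. Verw. Gebiete* **65** 181–237.

[5] Brown, L. D. and Zhang, C.-H. (1998). Asymptotic nonequivalence of nonparametric experiments when the smoothness index is 1/2. *Ann. Statist.* **26** 279–287.

[6] Donoho, D. L. and Liu, R. C. (1991). Geometrizing rates of convergence, II. *Ann. Statist.* **19** 633–667.

[7] Ermakov, M. S. (1990). Minimax detection of a signal in a Gaussian white noise. *Theory Probab. Appl.* **35** 667–679.

[8] Faÿ, G., Delabrouille, J., Kerkyacharian, G. and Picard, D. (2013). Testing the isotropy of high energy cosmic rays using spherical needlets. *Ann. Appl. Stat.* **7** 1040–1073.

[9] Guerra, F. and Toninelli, F. L. (2002). Quadratic replica coupling in the Sherrington–Kirkpatrick mean field spin glass model. *J. Math. Phys.* **43** 3704–3716.

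[10] Healy, D. M., Hendriks, H. and Kim, P. T. (1998). Spherical deconvolution. *J. Multivariate Anal.* **67** 1–22.

[11] Ingster, Yu. I., Sapatinas, T. and Suslina, I. A. (2012). Minimax signal detection in ill-posed inverse problems. *Ann. Statist.* **40** 1524–1549.

[12] Ingster, Yu. I. and Suslina, I. A. (2003). *Nonparametric Goodness-of-Fit Testing Under Gaussian Models*. Springer, New York.

[13] Jeon, J. M. and Van Keilegom, I. (2023). Density estimation and regression analysis on $\mathbb S^d$ in the presence of measurement error. arXiv:2301.03000.

[14] Kerkyacharian, G., Pham Ngoc, T. M. and Picard, D. (2011). Localized spherical deconvolution. *Ann. Statist.* **39** 1042–1068.

[15] Kim, P. T. and Koo, J.-Y. (2002). Optimal spherical deconvolution. *J. Multivariate Anal.* **80** 21–42.

[16] Kim, P. T., Koo, J.-Y. and Pham Ngoc, T. M. (2016). Supersmooth testing on the sphere over analytic classes. *J. Nonparametr. Stat.* **28** 84–115.

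[17] Kunisky, D., Wein, A. S. and Bandeira, A. S. (2019). Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. arXiv:1907.11636.

[18] Lacour, C. and Pham Ngoc, T. M. (2014). Goodness-of-fit test for noisy directional data. *Bernoulli* **20** 2131–2168.

[19] Le Cam, L. (1973). Convergence of estimates under dimensionality restrictions. *Ann. Statist.* **1** 38–53.

[20] Neveu, J. (1976). Sur l'espérance conditionnelle par rapport à un mouvement brownien. *Ann. Inst. H. Poincaré Sect. B* **12** 105–109.

[21] Nussbaum, M. (1996). Asymptotic equivalence of density estimation and Gaussian white noise. *Ann. Statist.* **24** 2399–2430.

[22] Perry, A., Wein, A. S. and Bandeira, A. S. (2020). Statistical limits of spiked tensor models. *Ann. Inst. Henri Poincaré Probab. Stat.* **56** 230–264.

[23] Perry, A., Wein, A. S., Bandeira, A. S. and Moitra, A. (2018). Optimality and sub-optimality of PCA I: Spiked random matrix models. *Ann. Statist.* **46** 2416–2451.

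[24] Polyanskiy, Y. and Wu, Y. (2019). Dualizing Le Cam's method for functional estimation, with applications to estimating the unseens. arXiv:1902.05616.

[25] van Rooij, A. C. M. and Ruymgaart, F. H. (1991). Regularized deconvolution on the circle and the sphere. In *Nonparametric Functional Estimation and Related Topics* 679–690. Kluwer, Dordrecht.

[26] von Bahr, B. and Esseen, C.-G. (1965). Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. *Ann. Math. Statist.* **36** 299–303.
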